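\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\numberwithin{equation}{section}

\title[Undecidability of bi-orderability]{Undecidability of bi-orderability for hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary~57M05, Secondary~20F60, 20F10, 06F15}
\keywords{bi-orderable group, hyperbolic 3-manifold, decision problem}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether the fundamental group of a closed hyperbolic 3-manifold is bi-orderable, and that some of these groups are bi-orderable but have no computable bi-ordering. The manifolds we construct are non-orientable. The same argument shows that bi-orderability is undecidable for word-hyperbolic graphs of free groups with cyclic edge groups.
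\end{abstract}

\maketitle

\section{Introduction}

A \emph{bi-ordering} of a group is a total ordering preserved by multiplication from both sides, and a group that has one is said to be \emph{bi-orderable}.

Much work has gone into finding criteria for the bi-orderability of a 3-manifold group. Boyer-Rolfsen-Wiest \cite{brw} gave a complete answer for manifolds, orientable or not, modelled on the seven non-hyperbolic geometries. Beyond these the main tool has been the Alexander polynomial. Perron-Rolfsen \cite{pr} proved that a fibered knot has bi-orderable group if all the roots of its Alexander polynomial are real and positive. In the other direction, bi-orderability forces at least one positive real root for fibered knots by Clay-Rolfsen \cite{cr}, for certain one-relator knot groups by Chiswell-Glass-Wilson \cite{cgw}, and for rationally homologically fibered knots by Ito \cite{ito}. None of these criteria is complete (see \cite{cdn}). By Cai-Clay \cite{cc}, the absence of generalized torsion does not characterize bi-orderable 3-manifold groups either.

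We prove that for the remaining geometry a complete and effective criterion does not exist.

\begin{theorem}
\label{theorem:main}
There is an algorithm which takes a Turing machine $T$ and produces a triangulated closed non-orientable hyperbolic 3-manifold $M_T$ such that $\pi_1(M_T)$ is bi-orderable if and only if $T$ never halts. In particular, no algorithm decides whether a closed hyperbolic 3-manifold has bi-orderable fundamental group.
\end{theorem}

So no test based on Alexander polynomials, twisted or not, or on any other computable invariant can recognize all the bi-orderable 3-manifold groups. This contrasts with the word, conjugacy, membership and isomorphism problems, which are solvable for hyperbolic 3-manifold groups (see \cite{afw}). It also contrasts with weaker forms of orderability: each $\pi_1(M_T)$ is left-orderable \cite{brw}, and is virtually bi-orderable by Agol's theorem \cite{agol}.

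Theorem \ref{theorem:main} determines the exact complexity of the problem. A group fails to be bi-orderable if and only if it has non-trivial elements $g_1,\ldots,g_n$ such that, for every choice of signs, some non-empty product of conjugates of $g_1^{\pm 1},\ldots,g_n^{\pm 1}$ is trivial (see \cite{bmr}). When the word problem is solvable such a certificate can be searched for. Hence the problem is $\Pi^0_1$-complete.

\begin{example}
If ZFC is consistent, then there is a closed hyperbolic 3-manifold whose group is bi-orderable although ZFC does not prove it. Indeed, ZFC verifies every certificate of non-bi-orderability. If it also proved every true instance of bi-orderability, a search through proofs would solve the halting problem.
\end{example}

Even when a bi-ordering exists, it may be impossible to compute one.

\begin{definition}
A bi-ordering of a finitely generated group is \emph{computable} if some algorithm decides whether a given word in the generators represents a positive element.
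\end{definition}

\begin{theorem}
\label{theorem:comp}
There is a closed non-orientable hyperbolic 3-manifold whose fundamental group is bi-orderable but has no computable bi-ordering.
\end{theorem}

The closest earlier results concern abstract groups. Bludov-Glass \cite{bg2} found a finitely presented bi-orderable group with unsolvable word problem. Darbinyan \cite{dar} found a finitely generated solvable bi-orderable group which has solvable word problem and no computable bi-ordering, and we follow him in using recursively inseparable sets.

The difficulty is that a 3-manifold group cannot contain a group with unsolvable word problem. Instead we make a prescribed set of relations hold \emph{modulo a convex subgroup, in every bi-ordering}. To do so we attach the relators to a disc with cross-caps and force the cores of all the cross-caps to have the same sign. The idea of putting an arbitrary presentation into a non-orientable 3-manifold comes from Panov-Petrunin \cite{pp} and Kapovich-Millson \cite{km}, where one recovers the presentation by killing the torsion carried by projective planes. Our groups have to be torsion-free, and an inequality takes the place of torsion. As in \cite{cr,ito}, we analyze a given bi-ordering through the top Archimedean quotient of a finitely generated subgroup. As in \cite{pr}, we construct bi-orderings from Magnus expansions.

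Non-orientability is essential for our argument, as we explain at the end of Section \ref{section:proof}. We do not know whether bi-orderability is decidable for orientable 3-manifolds, and in particular for knot complements in $S^3$.

\section{Proof of Theorem \ref{theorem:main}}
\label{section:proof}

We write $[a,b]=aba^{-1}b^{-1}$. Let $Q=\langle x_1,\ldots,x_n \mid r_1,\ldots,r_m\rangle$ be a finite presentation with non-empty relators, and let $h$ be a word in the $x_i^{\pm1}$. We say that $h$ \emph{survives} if it is non-trivial in some bi-orderable quotient of $Q$. We first construct a 3-manifold $M$ with boundary whose group is bi-orderable exactly when $h$ survives.

Take two new letters $v,w$ and put $\X=\{x_1,\ldots,x_n,v,w\}$. Let
\[ r_0=[[h,v],[h,w]], \]
written out letter by letter without cancellation. We \emph{decorate} a word $r=a_1a_2\cdots a_\ell$ with $a_i\in \X^{\pm1}$ by inserting a new letter after each $a_i$, to get $\widehat r=a_1e_1a_2e_2\cdots a_\ell e_\ell$. Decorating $r_0,\ldots,r_m$ and the words $xx^{-1}$, always with new letters, gives the words
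\begin{equation}
\label{eqn:words}
\widehat r_0,\ \widehat r_1,\ \ldots,\ \widehat r_m, \qquad x\,e_x\,x^{-1}e'_x \quad (x\in\X).
\end{equation}
Let $\E$ be the set of inserted letters. Each of them occurs exactly once in (\ref{eqn:words}). For $e\in\E$ we put
\[ \xi(e)=\begin{cases} 1 & (e \text{ occurs in } \widehat r_0, \text{ or } e=e_x),\\ -1 & (e=e'_x),\\ 0 & (e \text{ occurs in } \widehat r_j \text{ with } j\geq 1).\end{cases} \]

We draw the words (\ref{eqn:words}) on a surface. Start with an oriented disc $D$ and attach an untwisted band for each $x\in\X$. For each occurrence of $x^{\pm1}$ draw an arc along the band $x$, keeping these arcs disjoint. If an attaching interval contains $q$ endpoints of arcs, choose $q$ small intervals of $\partial D$ immediately next to it, and join them to the endpoints by $q$ nested arcs in $D$. Now each end of each arc leads to an interval of its own. A letter $e\in\E$ stands between two cyclically consecutive letters of $\X^{\pm 1}$. Attach an untwisted band $e$ from the interval where the first of the two arcs ends to the interval where the second begins. The arcs and the cores of these bands form \emph{disjoint simple closed curves} which spell the words (\ref{eqn:words}).

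Let $\Sigma$ be the union of $D$, the bands $e\in\E$, and further untwisted bands attached to unused intervals of $\partial D$. We choose the latter so that $\partial\Sigma$ is connected and the genus $g$ of $\Sigma$ satisfies $2g>|\E|$. Let $S$ be obtained from $\Sigma$ by attaching one half-twisted band with adjacent ends, and let $S^{+}$ be the union of $S$ and the bands $x\in\X$.

The surface $S$ is the boundary connected sum of $\Sigma$ and a M\"obius band, so it is a disc with $k=2g+1$ cross-caps. By a \emph{cross-cap system} we mean the cores $u_1,\ldots,u_k$ of disjoint M\"obius bands in $S$ whose complement is a disc with $k$ holes, oriented so that $[\partial S]=2\sum_j[u_j]$. With suitable paths to the base point the $u_j$ freely generate $\pi_1(S)$. So for $e\in\E$ we can write
\[ [e]=\sum_{j=1}^{k} c_j(e)[u_j]\in H_1(S;\Z). \]

\begin{lemma}
\label{lemma:crosscap}
There are a cross-cap system and an even integer $N>0$ such that for every $e\in\E$:
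\begin{enumerate}
\item[(a)] $\sum_j c_j(e)=N\xi(e)$.
\item[(b)] If $\xi(e)\neq0$, then $\xi(e)c_j(e)>0$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be the core of the M\"obius band summand, oriented so that $[\partial S]=2[a]$. Then $[a]=\sum_j[u_j]$ for every cross-cap system. We start from any system and change it twice by homeomorphisms fixing $\partial S$.

Let $\sigma\in H^1(S;\Z)$ be the class with $\sigma(u_j)=1$ for all $j$. Its restriction to $\Sigma$ is an integer multiple of a primitive class. Since $|\E|<2g$, some primitive class in $H^1(\Sigma;\Z)$ vanishes on $\E$. The mapping class group of $\Sigma$ acts transitively on primitive classes, and its elements extend to $S$ by the identity. Therefore we may assume that $\sum_jc_j(e)=\sigma(e)=0$ for all $e\in\E$.

Next we slide the cross-cap $a$ around loops. Let $\gamma$ be a simple closed curve in $\Sigma$, and let $\gamma'$ be a band sum of a parallel copy of $\gamma$ with the boundary of a neighborhood of $a$. Both curves lie in the orientable surface $S\setminus a$, they are disjoint, and $[\gamma']=[\gamma]\pm2[a]$. The product of opposite Dehn twists along $\gamma$ and $\gamma'$ fixes $[a]$ and sends $c\in H_1(\Sigma;\Z)$ to $c\pm2(c\cdot\gamma)[a]$. The functionals $c\mapsto c\cdot\gamma$ generate $H^1(\Sigma;\Z)$. Hence for every $\theta\in H^1(\Sigma;\Z)$ there is a homeomorphism $f$ of $S$ with
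\[ f_*(c)=c+2\theta(c)[a] \qquad (c\in H_1(\Sigma;\Z)). \]

Take an integer $p$ with $2p>|c_j(e)|$ for all $j$ and $e$. Since $\E$ is part of a basis of $H_1(\Sigma;\Z)$, we can choose $\theta$ with $\theta(e)=p\,\xi(e)$. Replacing each $u_j$ by $f^{-1}(u_j)$ changes $c_j(e)$ to $c_j(e)+2p\,\xi(e)$. This gives (a) and (b) with $N=2pk$.
\end{proof}

We fix such a system, and denote by $\sigma:\pi_1(S)\to\Z$ the homomorphism with $\sigma(u_j)=1$ for all $j$.

Let $V$ be obtained from $S^{+}\times[0,1]$ by attaching 2-handles along the curves (\ref{eqn:words}) in $S^{+}\times\{1\}$. These curves are two-sided, because they avoid the twisted band. Each 2-handle runs exactly once over some band $e$ which no other 2-handle uses, so it cancels a 1-handle. Thus $V$ is a non-orientable handlebody, and
\begin{equation}
\label{eqn:F}
F=\pi_1(V)=\big(\pi_1(S)\ast\langle\X\rangle\big)\big/\langle\!\langle \text{the words (\ref{eqn:words})}\rangle\!\rangle
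\end{equation}
is a free group. We use the same symbols for elements of $\pi_1(S)$ and for their images in $F$. The curves $u_j\subset S\times\{0\}\subset\partial V$ reverse the orientation of $V$. So they are non-trivial in $F$, and hence have infinite order.

Let $R$ be a M\"obius band with an open disc removed away from its core $u$. With suitable orientations of its boundary curves $y',y''$ we have
\[ \pi_1(R)=\langle u,y',y''\mid u^2=y'y''\rangle, \]
which is free on $u,y'$. Take copies $R_1,\ldots,R_k$ of $R$, and a solid torus $Y$ with core $y$. For each $j$, glue $R_j\times[0,1]$ to $V$ by identifying a M\"obius band neighborhood of $u$ in $R_j\times\{0\}$ with one of $u_j$ in $S\times\{0\}$, so that $u$ goes to $u_j$. Then glue the $2k$ annuli $\partial R_j\times[0,1]$ to disjoint longitudinal annuli in $\partial Y$, so that all the curves $y',y''$ become homotopic to $y$. Let $M$ be the resulting compact 3-manifold, and put $G=\pi_1(M)$.

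The manifold $M$ can be triangulated algorithmically from $Q$ and $h$. The only choice that is not explicit is the cross-cap system, and we can find one by searching through simplicial curves in iterated subdivisions of $S$.

By construction $M$ is a graph of aspherical spaces with $\pi_1$-injective edge spaces, so it is aspherical. The group $G$ is the fundamental group of a graph of groups with $k+2$ free vertex groups $F$, $\langle y\rangle$, $\pi_1(R_j)$, and $3k$ infinite cyclic edge groups. In particular, $F$ is a subgroup of $G$, $y\neq1$, and
\begin{equation}
\label{eqn:sign}
\text{each } u_j^2 \text{ is a product of two conjugates of } y \text{ in } G.
\end{equation}

\begin{lemma}
\label{lemma:hyp}
$G$ is word-hyperbolic. In particular it contains no $\Z^2$.
\end{lemma}

\begin{proof}
The classes of $u,y',y''$ in $H_1(R;\Z)$ are primitive and pairwise non-proportional. So these elements generate pairwise non-conjugate maximal cyclic subgroups of the free group $\pi_1(R)$. Therefore, in the Bass-Serre tree of $G$, two distinct edges at a vertex of type $R_j$ have stabilizers with trivial intersection. Every path of length three has such a vertex in its interior, so its pointwise stabilizer is trivial. The edge groups are quasiconvex in the vertex groups, and the combination theorem \cite{bf} applies.
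\end{proof}

The following lemma shows how a bi-ordering of $G$ recovers the presentation of $Q$.

\begin{lemma}
\label{lemma:necessary}
For every bi-ordering of $G$ there is a convex normal subgroup $C$ of $F$ such that $x_i\mapsto x_iC$ defines a homomorphism $Q\to F/C$, and $h\notin C$. In particular, if $G$ is bi-orderable then $h$ survives.
\end{lemma}

\begin{proof}
After reversing the ordering if necessary, we have $y>1$. By (\ref{eqn:sign}), $u_j>1$ for all $j$. Let $C$ be the smallest convex subgroup of $F$ containing the largest of the $u_j$. It contains all the $u_j$, so it contains the image of $\pi_1(S)$.

Call $c\in C$ \emph{dominant} if $c>1$ and $c$ lies in no proper convex subgroup of $C$. By H\"older's theorem (see \cite{bmr}), there is a homomorphism $\tau:C\to\R$ such that $\tau(c)>0$ exactly when $c$ is dominant. We have $\tau(u_j)\geq0$ for all $j$, with strict inequality for the largest $u_j$. Since $\tau(e)=\sum_jc_j(e)\tau(u_j)$, Lemma \ref{lemma:crosscap}(b) shows that
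\begin{equation}
\label{eqn:dominant}
e^{\xi(e)} \text{ is dominant whenever } \xi(e)\neq0.
\end{equation}

For $x\in\X$ we have $xe_xx^{-1}=(e'_x)^{-1}$. By (\ref{eqn:dominant}), $C$ is the smallest convex subgroup containing $e_x$, and also the smallest one containing $(e'_x)^{-1}$. Conjugation preserves the ordering, so $xCx^{-1}=C$. As $F$ is generated by $\X$ and the image of $\pi_1(S)$, the subgroup $C$ is normal in $F$. It follows that every conjugate in $F$ of a dominant element is dominant.

All the letters of $\E$ lie in $C$. So the relations $\widehat r_j=1$ give $r_j\in C$, and we get a homomorphism $Q\to F/C$. The group $F/C$ is bi-orderable because $C$ is convex.

Assume that $h\in C$. Then $[h,v]$ and $[h,w]$ lie in $C$. Their commutator is $r_0$, so $\tau(r_0)=0$. On the other hand, write $r_0=a_1\cdots a_\ell$ and $\widehat r_0=a_1e_1\cdots a_\ell e_\ell$, and put $p_i=a_1\cdots a_i$. Then
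\[ 1=\widehat r_0=(p_1e_1p_1^{-1})(p_2e_2p_2^{-1})\cdots(p_\ell e_\ell p_\ell^{-1})\,r_0. \]
Each $p_ie_ip_i^{-1}$ is dominant by (\ref{eqn:dominant}). Applying $\tau$ gives $0>0$, which is absurd.
\end{proof}

For the converse we need two ways of constructing bi-orderings. The first is standard. By an \emph{ordered $\Gamma$-set} we mean a set with an action of $\Gamma$ and an invariant total ordering.

\begin{lemma}
\label{lemma:lex}
Let $K_1\supset K_2\supset\cdots$ be normal subgroups of a group $\Gamma$ with trivial intersection. Assume that $\Gamma/K_1$ is bi-orderable, and that each $K_i/K_{i+1}$, with the conjugation action, embeds equivariantly in $\Z[\Omega_i]$ for some ordered $\Gamma$-set $\Omega_i$. Then $\Gamma$ is bi-orderable.
\end{lemma}

\begin{proof}
Call a non-zero element of $\Z[\Omega_i]$ positive if the largest element of its support has a positive coefficient. This is a $\Gamma$-invariant ordering. Give $\gamma\neq1$ the sign of its image in $\Gamma/K_1$ if $\gamma\notin K_1$, and the sign of its image in $\Z[\Omega_i]$ if $\gamma\in K_i\setminus K_{i+1}$. The positive elements form a conjugation-invariant semigroup which contains exactly one of $\gamma$ and $\gamma^{-1}$ for each $\gamma\neq1$.
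\end{proof}

\begin{lemma}
\label{lemma:lift}
Let $\Gamma$ be the fundamental group of a finite graph of finitely generated free groups, with vertex groups $\Gamma_\nu$ and edge groups $\Gamma_\varepsilon$. Suppose we are given surjections $\Gamma_\nu\to\overline\Gamma_\nu$ which are injective on the incident edge groups. Let $\overline\Gamma$ be the fundamental group of the graph of groups obtained by replacing each $\Gamma_\nu$ with $\overline\Gamma_\nu$. If $\overline\Gamma$ is bi-orderable, then so is $\Gamma$.
\end{lemma}

\begin{proof}
Let $K$ be the kernel of the natural surjection $\Gamma\to\overline\Gamma$. The edge groups inject into $\overline\Gamma$. So $K$ acts on the Bass-Serre tree of $\Gamma$ with trivial edge stabilizers and free vertex stabilizers, and therefore $K$ is free.

We have $H_1(K;\Z)=H_1(\Gamma;\Z\overline\Gamma)$. Consider the Mayer-Vietoris sequence of $\overline\Gamma$-modules, with coefficients in $\Z\overline\Gamma$,
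\[ \bigoplus_\varepsilon H_1(\Gamma_\varepsilon)\to\bigoplus_\nu H_1(\Gamma_\nu)\to H_1(\Gamma)\to\bigoplus_\varepsilon H_0(\Gamma_\varepsilon)\to\bigoplus_\nu H_0(\Gamma_\nu). \]
The first term vanishes because $\Z\overline\Gamma$ is a free $\Z\Gamma_\varepsilon$-module. The last map is the boundary map of the Bass-Serre tree of $\overline\Gamma$, so it is injective. Hence $H_1(K;\Z)\cong\bigoplus_\nu H_1(\Gamma_\nu;\Z\overline\Gamma)$. Since $\Gamma_\nu$ is the fundamental group of a finite graph, $H_1(\Gamma_\nu;\Z\overline\Gamma)$ is a submodule of a free module of 1-chains. Thus $H_1(K;\Z)$ embeds equivariantly in $\Z[\Omega]$, where $\Omega=\overline\Gamma\times\{1,\ldots,d\}$ for some $d$. With the lexicographic ordering this is an ordered $\Gamma$-set.

Let $K=K_1\supset K_2\supset\cdots$ be the lower central series. By the theorems of Magnus and Witt \cite[Chapter 5]{mks}, its intersection is trivial and $K_i/K_{i+1}$ embeds naturally in $H_1(K;\Z)^{\otimes i}$. The latter embeds in $\Z[\Omega]^{\otimes i}=\Z[\Omega^i]$, as all these groups are torsion-free. Order $\Omega^i$ lexicographically and apply Lemma \ref{lemma:lex}.
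\end{proof}

\begin{lemma}
\label{lemma:sufficient}
If $h$ survives, then $G$ is bi-orderable.
\end{lemma}

\begin{proof}
Let $B$ be a bi-orderable quotient of $Q$ in which $h\neq1$. Let $\langle\ ,\ \rangle$ be the bilinear form on $\Z[B]$ for which $B$ is an orthonormal basis. Consider the Heisenberg group $\mathcal H=\Z[B]\times\Z[B]\times\Z$, with product
\[ (\alpha,\beta,i)(\alpha',\beta',i')=(\alpha+\alpha',\ \beta+\beta',\ i+i'+\langle\alpha,\beta'\rangle). \]
The group $B$ acts on $\mathcal H$ by left multiplication on the first two coordinates. In $\mathcal H\rtimes B$ the element $z=(0,0,1)$ is central, and
\[ [(\alpha,0,0),(0,\beta,0)]=z^{\langle\alpha,\beta\rangle}. \]
The quotient $(\mathcal H\rtimes B)/\langle z\rangle=\Z[B\sqcup B]\rtimes B$ is bi-orderable by Lemma \ref{lemma:lex}.

Let $\ell$ be the length of $r_0$ and put $\lambda=-N\ell/2$. We define $\rho:F\to\mathcal H\rtimes B$ by sending each $x_i$ to its image in $B$, and by
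\[ \rho(s)=z^{\sigma(s)}\quad(s\in\pi_1(S)),\qquad \rho(v)=(\lambda\cdot1_B,0,0),\qquad \rho(w)=(0,1_B,0). \]
We check the relations in (\ref{eqn:F}). By Lemma \ref{lemma:crosscap}(a), $\rho(e)=z^{N\xi(e)}$ for $e\in\E$. So the words $\widehat r_1,\ldots,\widehat r_m$ and $xe_xx^{-1}e'_x$ are sent to $1$. Also,
\[ \rho([h,v])=(\lambda(h-1_B),0,0),\qquad \rho([h,w])=(0,h-1_B,0). \]
Since $h\neq1$ in $B$, we have $\langle h-1_B,h-1_B\rangle=2$. Therefore $\rho(\widehat r_0)=z^{2\lambda}z^{N\ell}=1$, and $\rho$ is well defined. Put $E=\rho(F)$, and note that $\rho(u_j)=z$ for all $j$.

We map the other vertex groups of $G$ onto $\langle z\rangle$ by sending each of $u,y',y'',y$ to $z$. This respects the relation $u^2=y'y''$. At both of its ends, each edge group is now mapped isomorphically onto $\langle z\rangle$, with its preferred generator going to $z$. The underlying graph has first Betti number $2k-1$. So the group $\overline G$ of Lemma \ref{lemma:lift} is
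\[ \overline G=\langle E,t_1,\ldots,t_{2k-1}\mid [t_i,z]=1\ \ (1\leq i\leq 2k-1)\rangle. \]
In this group $z$ is central of infinite order, and $\overline G/\langle z\rangle$ is the free product of $E/\langle z\rangle$ and a free group. A free product of bi-orderable groups is bi-orderable by Vinogradov's theorem \cite{vin}. Hence $\overline G$ is bi-orderable by Lemma \ref{lemma:lex}, and $G$ is bi-orderable by Lemma \ref{lemma:lift}.
\end{proof}

Next we close up $M$ by Davis' reflection group trick. The point is that this operation preserves bi-orderability.

\begin{lemma}
\label{lemma:closed}
From $M$ one can construct a triangulated closed non-orientable hyperbolic 3-manifold $\widehat M$ such that $G$ is a subgroup of $\pi_1(\widehat M)$, and $\pi_1(\widehat M)$ is bi-orderable if and only if $G$ is.
\end{lemma}

\begin{proof}
Choose a triangulation $L$ of $\partial M$ which is flag and in which every 4-cycle has a diagonal. Every triangulated surface has such a subdivision \cite{ps}, so one can be found by a search. Let $L^0$ be its vertex set. For $s\in L^0$ let $D_s$ be the closed star of $s$ in the barycentric subdivision. Put
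\[ \widehat M=\big((\Z/2)^{L^0}\times M\big)/\sim, \qquad (\alpha,p)\sim(\alpha+s,p)\quad\text{for }p\in D_s. \]
Let $\widetilde L$ be the lift of $L$ to the boundary of the universal cover of $M$. It is again flag, and its 4-cycles have diagonals. Let $W$ be the right-angled Coxeter group on the 1-skeleton of $\widetilde L$. Let $W_0$ be the kernel of the map $W\to(\Z/2)^{L^0}$ sending each generator to the vertex below it. The group $G$ acts on $W$ and $W_0$ by permuting the generators. By \cite[Section 11.1]{dav}, $\widehat M$ is a closed aspherical manifold and
\[ \pi_1(\widehat M)\cong W_0\rtimes G. \]
It is non-orientable since it contains $M$. If $\pi_1(\widehat M)$ is bi-orderable, so is its subgroup $G$.

Let $A$ be the right-angled Artin group on the 1-skeleton of $\widetilde L$. We use a variant of a well-known embedding (cf. \cite{cw}). For a word $s_1\cdots s_q$ in the generators of $W$, put
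\[ \iota(s_1\cdots s_q)=s_1^{\epsilon_1}\cdots s_q^{\epsilon_q}\in A, \]
where $\epsilon_i=1$ if the number of $j<i$ such that $s_j$ and $s_i$ lie over the same vertex of $L$ is even, and $\epsilon_i=-1$ otherwise. This element is unchanged when we delete a subword $ss$. It is also unchanged when we exchange two consecutive letters which are adjacent in $\widetilde L$, since they lie over different vertices. So $\iota$ is well defined on $W$. It is $G$-equivariant, and its restriction to $W_0$ is a homomorphism. It is injective, since its composition with the natural map $A\to W$ is the identity. Thus $\pi_1(\widehat M)$ embeds in $A\rtimes G$.

Let $\Omega_i$ be the set of positive words of length $i$ in the vertices of $\widetilde L$, modulo commutation of adjacent vertices. The Magnus expansion $s\mapsto1+s$ embeds $A$ in the group of units of the ring $\prod_{i\geq0}\Z[\Omega_i]$ (see \cite{dk,wade}; each element involves only finitely many generators). Let $A_i$ consist of the elements whose expansion has no terms of degree $1,\ldots,i-1$. These are normal subgroups of $A\rtimes G$ with $A_1=A$ and trivial intersection. Taking the part of degree $i$ gives an equivariant embedding
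\begin{equation}
\label{eqn:magnus}
A_i/A_{i+1}\hookrightarrow\Z[\Omega_i],
\end{equation}
where $A$ acts trivially and $G$ acts by permuting the letters.

Assume that $G$ is bi-orderable. It acts freely on the vertices of $\widetilde L$, so they form an ordered $G$-set. We order $\Omega_i$ by comparing lexicographically least representatives. This ordering is $G$-invariant, so $A\rtimes G$ is bi-orderable by Lemma \ref{lemma:lex}. Hence $\pi_1(\widehat M)$ is bi-orderable.

It remains to prove that $\widehat M$ is hyperbolic, whether or not $G$ is bi-orderable. Suppose that $W_0\rtimes G$ has a subgroup $P\cong\Z^2$. By Lemma \ref{lemma:hyp}, $P$ does not inject into $G$, so it contains some $a\in W_0\setminus\{1\}$. By Moussong's theorem \cite[Section 12.6]{dav}, every subgroup of $W$ generated by finitely many vertices is word-hyperbolic. So $P\not\subset W_0$, and $P$ contains an element $b\gamma$ with $b\in W_0$ and $\gamma\in G\setminus\{1\}$. Then $\gamma a\gamma^{-1}=b^{-1}ab$. If $\iota(a)\in A_i\setminus A_{i+1}$, it follows that its image under (\ref{eqn:magnus}) is a non-zero element fixed by $\gamma$. Thus $\gamma$ preserves a non-empty finite set of vertices of $\widetilde L$. This is impossible, since $G$ is torsion-free and acts freely.

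So $\widehat M$ is closed and aspherical, and its group contains no $\Z^2$. By the geometrization theorem its orientation double cover is hyperbolic. By \cite{dl} the covering involution is conjugate to an isometry, so $\widehat M$ is hyperbolic.
\end{proof}

If $Q$ is bi-orderable, then $h$ survives exactly when $h\neq1$ in $Q$. So taking for $Q$ the group of Bludov-Glass \cite{bg2} already proves that bi-orderability of $\pi_1(\widehat M)$ is undecidable. For the full statement of Theorem \ref{theorem:main}, and for Theorem \ref{theorem:comp}, we need more control over $Q$. As in \cite{bg2}, we start from a left-orderable group.

\begin{lemma}
\label{lemma:input}
Let $I,J$ be disjoint recursively enumerable sets of positive integers. There are a finitely presented group $Q$, a bi-orderable quotient $B$ of $Q$, and a computable sequence of words $h_0,h_1,h_2,\ldots$ such that
\[ h_i=1 \text{ in } Q\ \ (i\in I),\qquad h_i=h_0 \text{ in } Q\ \ (i\in J),\qquad h_i\neq1 \text{ in } B\ \ (i\notin I). \]
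\end{lemma}

\begin{proof}
Consider Hall's group \cite{hall}, generated by $a,t$ subject to the relations that all the elements $c_i=[a,t^{i+1}at^{-i-1}]$, $i\geq0$, are central. It is a central extension of $\Z\wr\Z$ by the free abelian group on the $c_i$. Add the relations $c_i=1$ for $i\in I$ and $c_i=c_0$ for $i\in J$. The result is recursively presented. It is a central extension of $\Z\wr\Z$ by the free abelian group on the $c_i$ with $i\notin I\cup J$. So it is left-orderable, and $c_i\neq1$ for $i\notin I$.

By \cite{bg1}, every finitely generated, recursively presented, left-orderable group embeds in a finitely presented left-orderable group. Let $\Lambda$ be such an overgroup of our group. By the Haglund-Wise version of the Rips construction \cite[Section 10]{hw}, there is a surjection $\Gamma\to\Lambda$ with finitely generated kernel, where $\Gamma$ is finitely presented and virtually embeds in a right-angled Artin group. Choose a normal subgroup $\Gamma_0\subset\Gamma$ of finite index $d$ which embeds in a right-angled Artin group. It is finitely presented, and it is bi-orderable by (\ref{eqn:magnus}) and Lemma \ref{lemma:lex}. Let $\Lambda_0$ be the image of $\Gamma_0$ in $\Lambda$. The kernel $K$ of $\Gamma_0\to\Lambda_0$ is finitely generated.

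Lifting $c_i$ to $\Gamma$, taking the $d$-th power and rewriting, we compute a word $\gamma_i$ in the generators of $\Gamma_0$ which maps to $c_i^d$. Then $\gamma_i\in K$ for $i\in I$, $\gamma_i\in\gamma_0K$ for $i\in J$, and $\gamma_i\notin K$ for $i\notin I$. Put
\[ Q=\langle\Gamma_0,b\mid [b,K]=1\rangle,\qquad h_i=[\gamma_i,b],\qquad B=\Z[\Lambda_0]\rtimes\Gamma_0. \]
The group $Q$ is finitely presented and has the first two properties. It maps onto $B$ by sending $b$ to the basis element $1$ of $\Z[\Lambda_0]$. This sends $h_i$ to $c_i^d-1\in\Z[\Lambda_0]$, which is non-zero for $i\notin I$. Finally, a left-ordering makes $\Lambda_0$ an ordered $\Gamma_0$-set, so $B$ is bi-orderable by Lemma \ref{lemma:lex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Number the Turing machines by positive integers. Apply Lemma \ref{lemma:input} with $I$ the set of numbers of halting machines and $J=\emptyset$. Then $h_i$ survives if and only if $i\notin I$. For the machine $T$ with number $i$, let $M_T$ be the manifold $\widehat M$ constructed from $Q$ and $h_i$. By Lemmas \ref{lemma:necessary}, \ref{lemma:sufficient} and \ref{lemma:closed}, $\pi_1(M_T)$ is bi-orderable if and only if $T$ never halts.
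\end{proof}

Apart from Lemma \ref{lemma:input}, the argument makes no assumption on $Q$ or $h$, and the intermediate group $G$ is built from free groups alone. So we have proved the following general statement.

\begin{theorem}
\label{theorem:general}
From a finite presentation of a group $Q$ and a word $h$ one can construct a closed hyperbolic 3-manifold $\widehat M$, and a finite graph of finitely generated free groups with infinite cyclic edge groups and word-hyperbolic fundamental group $G$, such that the following are equivalent.
\begin{enumerate}
\item $h$ is non-trivial in some bi-orderable quotient of $Q$.
\item $G$ is bi-orderable.
\item $\pi_1(\widehat M)$ is bi-orderable.
\end{enumerate}
In particular, bi-orderability is undecidable for word-hyperbolic graphs of free groups with cyclic edge groups.
\end{theorem}

\begin{remark*}
The pieces $R_j\times[0,1]$ and $Y$ force the top Archimedean quotient of $\pi_1(S)$ to be non-zero on a prescribed element. This has no direct orientable analogue. Let $S'$ be a surface of genus at least two with connected boundary, lying in the boundary of a compact orientable 3-manifold $M'$. By Poincar\'e duality the image of $H^1(M';\R)\to H^1(S';\R)$ has dimension at least two. So some non-zero class in this image vanishes on any prescribed element. If $\pi_1(M')$ is bi-orderable, that class can be used as the first step of a lexicographic bi-ordering.
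\end{remark*}

\section{Proof of Theorem \ref{theorem:comp}}

Let $I,J$ be disjoint recursively enumerable sets of positive integers which are recursively inseparable, that is, no recursive set contains $I$ and is disjoint from $J$. Take $Q$ and $h_0,h_1,\ldots$ from Lemma \ref{lemma:input}. Let $F\subset G\subset\pi_1(\widehat M)$ be the groups constructed in Section \ref{section:proof} from $Q$ and $h=h_0$.

\begin{proof}[Proof of Theorem \ref{theorem:comp}]
Since $0\notin I$, the word $h_0$ survives. So $\pi_1(\widehat M)$ is bi-orderable by Theorem \ref{theorem:general}.

Assume that it has a computable bi-ordering $<$. Lemma \ref{lemma:necessary} gives a convex normal subgroup $C\subset F$ with $h_0\notin C$, such that all the relations of $Q$ hold in $F/C$. After reversing the ordering if necessary, we have $h_0>1$, so $h_0C$ is positive in $F/C$. Regard the $h_i$ as elements of $F$. The set
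\[ Z=\{\,i\geq1 \mid h_i^2<h_0\,\} \]
is recursive. If $i\in I$, then $h_i^2\in C$, so $h_i^2<h_0$. If $i\in J$, then $h_i^2C=h_0^2C>h_0C$, so $h_i^2>h_0$. Thus $Z$ contains $I$ and is disjoint from $J$, contrary to the choice of $I$ and $J$.
\end{proof}

\end{document}
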